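# Recognising degree sequences of bipartite graphs is NP-hard under quasi-polynomial reductions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that deciding whether a sequence of integers is the degree sequence of a bipartite graph is NP-hard, under reductions that take time $2^{O(\log^3N)}$ on inputs of size $N$. So, unless every problem in NP can be solved in quasi-polynomial time, these sequences have no efficiently checkable characterisation, which answers a 1981 question of Rao in the negative. The reduction is close to optimal: under the Exponential Time Hypothesis, the exponent $3$ cannot be replaced by anything smaller than $2$.

## 1 Introduction

A sequence of integers is *graphic* if it is the degree sequence of a simple graph. Erdős and Gallai [5] characterised graphic sequences by a parity condition and a short list of inequalities, and much of the subject rests on this criterion. For example, Balister, Donderwinkel, Groenland, Johnston and Scott [1] read the inequalities as a condition on the area between two lattice paths, and deduced that there are $(c+o(1))4^n/n^{3/4}$ graphic sequences of length $n$. They ask what happens for other natural classes. For one of the most basic classes, even the first step is missing: which sequences are degree sequences of bipartite graphs?

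If we are told which entries belong to each vertex class, the Gale–Ryser theorem [6, 14] gives the answer. Without this information, the question is the first open problem in Rao's survey [13]. We call the decision problem *bipartite degree realisation* (BDR). Polynomial-time algorithms are known for special sequences, by work of Bar-Noy, Böhnlein, Peleg and Rawitz [2] and of Miklós [11], and Wang [15] gave a practical algorithm. A recent preprint [17] gives a strongly subexponential algorithm. We know of no earlier proof of the following.

**Theorem 1.1.** *BDR is NP-hard under deterministic many-one reductions running in time $2^{O(\log^3N)}$, where $N$ is the size of the input.*

Here are the immediate consequences. ETH denotes the Exponential Time Hypothesis [8], and $n$ is the length of the sequence.

**Corollary 1.2.**

1. *BDR has no quasi-polynomial algorithm, unless every problem in NP has one.*
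2. *There are no certificates of non-realisability checkable in quasi-polynomial time, unless every problem in coNP has such certificates.*
3. *Under ETH, BDR cannot be solved in time $2^{2^{o((\log n)^{1/3})}}$.*

The second statement rules out a min–max theorem, even one with exponentially many inequalities, each easy to evaluate.

One might hope to improve Theorem 1.1 to ordinary NP-hardness. To show that this is unlikely, we include a proof of the following upper bound. We claim no priority for subexponential algorithms; see [17].

**Proposition 1.3.** *BDR can be solved in time $2^{2^{O(\sqrt{\log n})}}$.*

Under ETH, therefore, no reduction from 3-SAT runs in time $2^{o(\log^2N)}$, and the complexity of BDR is $2^{2^{(\log n)^{\Theta(1)}}}$. We do not determine the exponent of $\log n$, which lies between $1/3$ and $1/2$.

**The proof and a connection to tournaments.** We recast BDR as the problem of splitting a list of scores between two bipartite tournaments. The two tournaments can be arranged to wind around each other, so that their inequalities form a large grid in which we encode an NP-hard problem. The difficulty is to exclude all unintended splittings, and we use three devices.

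- The columns of the grid form a Cantor set built from a continued fraction. A single congruence then holds the surrounding elements in place.
- The rows are separated by corridors whose lengths come from a lopsided binary tree. The only large-scale way to cheat is then to empty a whole subtree in one tournament.
- A second congruence forbids emptying a subtree.

**Related problems.** Degree realisation is NP-complete for 3-uniform hypergraphs [4] and for planar graphs [16]. For bipartite multigraphs it is NP-hard when the degrees are exponentially large [3]. In BDR all entries are less than $n$, so large numbers are not available as a source of hardness. Miklós [11] used vertices of large degree and a congruence to force structure in a padding reduction, and Lemma 2.2 below is in the same spirit.

**Paper overview.** Section 2 contains the reformulation. In Section 3 we give the reduction and prove Theorem 1.1, apart from two lemmas that are postponed to Section 4. Section 5 proves Proposition 1.3, and Section 6 lists open problems.

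## 2 Reformulation and notation

Lists of integers are treated as multisets, and $\Sigma X$ is the sum of $X$.

### 2.1 Two tournaments

A *bipartite tournament* is an orientation of a complete bipartite graph, and the *score* of a vertex is its out-degree. For $X\subseteq A$ and $Y\subseteq B$, define the *slack*
$$\sigma(X,Y)=\Sigma X+\Sigma Y-|X||Y|.$$
If $A$ and $B$ are the score lists of the two classes of a bipartite tournament, this is the number of arcs leaving $X\cup Y$. We use the following form of the Gale–Ryser theorem.

**Theorem 2.1** (Moon [12]). *Lists $A,B$ are the score lists of a bipartite tournament if and only if $\sigma(A,B)=0$ and $\sigma(X,Y)\ge0$ for all $X\subseteq A$, $Y\subseteq B$.*

We call such a pair *feasible*. Let $S_0,S_1$ be lists of non-negative integers, called *sides*. A *splitting* consists of partitions $S_\epsilon=A_\epsilon\cup B_\epsilon$ for $\epsilon=0,1$. Its *layer* $\epsilon$ is the pair $(A_{1-\epsilon},B_\epsilon)$. The splitting is *valid* if both layers are feasible and $|A_1|=|B_1|$.

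**Lemma 2.2.** *Suppose that $|S_1|=2r$, $\max S_0\le r$ and $\Sigma S_0+\Sigma S_1=r|S_0|$. The sequence with entries $r+z$ $(z\in S_1)$ and $r-z$ $(z\in S_0)$ has a bipartite realisation if and only if there is a valid splitting.*

*Proof.* Take a realisation with classes $A_0\cup A_1$ and $B_0\cup B_1$, and let $e_\epsilon$ be the number of edges inside $S_\epsilon$. Subtracting the degree sums of the two sides gives $e_1-e_0=r^2$. So $S_1$ spans $K_{r,r}$ and $e_0=0$. In each layer, direct a pair from $S_1$ to $S_0$ if it is an edge, and from $S_0$ to $S_1$ otherwise. This gives the required scores. The construction is reversible. ∎

### 2.2 Chains

A *chain* is a coordinatewise non-decreasing sequence of integer points starting at $(0,0)$, with some elements assigned to each step. A step from $(u,v)$ to $(u',v')$ has

- $u'-u$ *$A$-elements*, with scores in $[v,v']$, and
- $v'-v$ *$B$-elements*, with scores in $[u,u']$.

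The *offset* of an element is its score minus $v$ or minus $u$, respectively. The slack at a point of the chain is the slack of all the preceding elements. Along a step it increases by the *excess*, which is the sum of the offsets minus $(u'-u)(v'-v)$.

A step is *safe* if its $A$-offsets lie in $[\alpha,\alpha']$ and its $B$-offsets lie in $[\beta,\beta']$, where $\alpha,\beta\ge0$ and $(\alpha'-\alpha)(\beta'-\beta)\le\alpha\beta$.

**Lemma 2.3.** *If all steps are safe, the slack is non-negative at every point, and the final slack is zero, then the elements of the chain form a feasible pair.*

*Proof.* To minimise $\sigma(X,Y)$, we may let $X$ consist of the $A$-elements before some step and $x$ of those in it. Adding an element $b$ to $Y$ changes the slack by $b-|X|$. So we may let $Y$ consist of the $B$-elements before the same step and $y$ of those in it. Then
$$\sigma(X,Y)\ge\alpha x+\beta y-xy=\alpha\beta-(x-\beta)(y-\alpha).$$
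This is non-negative if $y\le\alpha$, if $x\le\beta$, or if both $\beta\le x\le\beta'$ and $\alpha\le y\le\alpha'$.

If $y\ge\alpha'$, add the remaining $A$-elements of the step, and then the remaining $B$-elements. This does not increase the slack, and it brings us to the next point of the chain. The case $x\ge\beta'$ is symmetric. ∎

### 2.3 A problem on a grid

An instance of the *grid problem* consists of integers $c_{ij}$ $(1\le i\le I,\ 1\le j\le T)$ and $g_{ij}$ $(0\le i\le I,\ 0\le j\le T)$, written in unary, with $g_{0j}=g_{Ij}=0$. We seek $x_{ij}\in\{0,1\}$ such that the numbers
$$m_{ij}=\sum_{i'\le i}c_{i'j}x_{i'j}\quad(1\le j\le T),\qquad m_{i0}=m_{i,T+1}=0$$
satisfy
$$m_{ij}\le m_{i,j+1}+g_{ij}\qquad(0\le i\le I,\ 0\le j\le T).\tag{2.1}$$
Note that (2.1) forces $m_{Ij}=0$.

**Lemma 2.4.** *The grid problem is NP-hard.*

*Proof.* We reduce from exact cover by 3-sets [7]. Let the sets be indexed by $2,\dots,N$, and let the ground set have size $3t$, where $t\le N$. We need $z\in\{0,1\}^N$ with $z_1=1$ such that, for each point, the $z_k$ of the sets containing it sum to $z_1$. List these equations as $\sum_ka_{jk}z_k=0$ for $1<j<T$. For $j=1$ and $j=T$ take the equation $\sum_{k\ge2}z_k-tz_1=0$.

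Put $I=2N$, $H=10N$, $c_{2k-1,j}=H+a_{jk}$ and $c_{2k,j}=-H$. Then $m_{ij}$ is within $2N$ of $H\mu_{ij}$, where $\mu_{ij}=x_{1j}-x_{2j}+\dots\pm x_{ij}$ and $\mu_{i0}=\mu_{i,T+1}=0$. For $0<i<I$ put $g_{ij}=H\gamma_{ij}+4N$, where $\gamma_{10}=-1$, $\gamma_{iT}=1$ for odd $i$, and all other $\gamma_{ij}$ are zero. For these $i$, (2.1) is equivalent to $\mu_{ij}\le\mu_{i,j+1}+\gamma_{ij}$.

So (2.1) says that $x_{2k,j}=x_{2k-1,j}$, that this bit is non-decreasing in $j$ and equals $1$ for $k=1$, and that the bits in row $j$ satisfy equation $j$. The first and last equations force all rows to agree. ∎

## 3 Proof of the main result

### 3.1 Parameters

Fix an instance of the grid problem of size $N$. Choose $D=O(\log N)$ so that $2^D$ exceeds $I$, $T+10$, all $|c_{ij}|$ and $|g_{ij}|$, and a large absolute constant. By adding zero columns, assume that $I=2^D-1$. Put $c_{ij}=0$ for $j\notin[1,T]$ and $g_{ij}=0$ for $j>T$. Set
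$$J=2^{D+1},\quad\Lambda=10^{5D},\quad\Gamma=\Lambda^3,\quad Q=\Gamma^{2D+5},\quad\lambda=Q^2,$$
$$q_{-3}=0,\quad q_{-2}=Q,\quad q_{d+1}=\lambda q_d-q_{d-1},$$
$$w=q_{D+1},\quad W=q_{D+2},\quad M=W^9.$$
Each $q_d$ with $d>-2$ is between $\lambda-1$ and $\lambda$ times its predecessor, so $\log M=O(D^3)$. All implied constants are absolute, and "side $j$" means side $j\bmod2$.

**Phases.** Let $\theta_d=q_{D-1-d}/W$ for $-3\le d\le D+2$. The *phase* of a multiple $z$ of $Q$ is $\theta(z)=z\theta_{-2}/Q\in\mathbb R/\mathbb Z$. The $\theta_d$ satisfy the same recurrence as the $q_d$, and $\theta_{-3}=1$. Hence $\theta(q_d)=\theta_d$, and multiples of $W$ have phase zero. Also
$$\theta_{d+1}\le\theta_d/(\lambda-1),\qquad q_d\theta_d\le2Q/\lambda,\qquad1/\lambda\le\theta_{-2}\le2/\lambda.\tag{3.1}$$
It follows that every interval of length $2q_{-1}=2\lambda Q$ contains a multiple of $Q$ with phase in $(0,2/\lambda]$, and another with phase in $[-2/\lambda,0)$.

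**Corridor lengths.** Label the nodes of the complete binary tree with $D$ levels by pairs $(h,v)$. The root has $h=v=4\cdot100^{2D}M$. The left and right children of $(h,v)$ are
$$(h/100,\ v/100^2)\qquad\text{and}\qquad(h/100^2,\ v/100).$$
List the labels in the order left subtree, node, right subtree, as $(n_1,n_2),(n_3,n_4),\dots,(n_{J-3},n_{J-2})$. Call $j$ a *leaf index* if $n_j$ belongs to a leaf. Let $n_0=n_{J-1}=4\cdot100^{2D+1}M$, and put
$$\rho_{-1}=\rho_0=16W,\qquad\rho_{j+1}=\rho_{j-1}+n_j,\qquad r=\rho_J.$$
Every $n_j$ is a multiple of $4M$, and every $\rho_j$ is at most $\Lambda M$. For $0\le j<J$, *row $j$* will be the set of elements on side $j$ with scores in $[\rho_j-7W,\rho_j+W]$.

**Columns.** Write $i=\sum_{d=1}^Di_d2^{d-1}$ in binary. Put $e_j=(-1)^{j+1}4j$, $k_d(i,j)=(2i_d-1)\Lambda+e_j$, and
$$\pi_{ij}=\rho_j-2w+\sum_{d=1}^Dk_d(i,j)\,q_d\qquad(0\le i\le I).$$
These points increase with $i$ and lie in $(\rho_j-3w,\rho_j-w)$.

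For $i\ge1$, *cell $(i,j)$* is the interval $[\pi_{i-1,j},\pi_{ij}]$. Its *level* is the least $d$ with $i_d=1$. Its length is $\ell_i=2\Lambda(q_d-q_{d-1}-\dots-q_1)$. Its midpoint is $o_{ij}+e_j(q_1+\dots+q_d)$, where
$$o_{ij}=\rho_j-2w+\sum_{d'>d}k_{d'}(i,j)\,q_{d'}.$$
By (3.1), the phase of $o_{ij}$ is at most $\theta_d/2$ in absolute value.

**Switches.** If $c_{ij}\ne0$, then cell $(i,j)$ contains two elements called *switches*. Each has a vector $\mathbf k=(k_0,\dots,k_{D+1})$. We take $k_{D+1}=1$, and for $1\le d\le D$ we take $k_d=k_d(i,j)$ if $d$ exceeds the level of the cell, and $k_d=0$ otherwise. The first switch has $k_0=0$ and the second has $k_0=c_{ij}$. With $\epsilon=j\bmod2$, the score of a switch is
$$\rho_j-2w+\sum_{d=0}^Dk_dq_d+\sum_{d=0}^{D+1}k_d\,\Gamma^{d+\epsilon(D+2)}.\tag{3.2}$$
Both scores are within $q_1$ of $o_{ij}$. They differ by $c_{ij}\Delta_j$, where $\Delta_j=q_0+\Gamma^{\epsilon(D+2)}$. There are at most $\Lambda$ switches in total, and $|k_d|\le2\Lambda$.

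### 3.2 The template

We define $S_0$ and $S_1$ together with a reference splitting, the *template*, which need not be valid. Each of its layers is a chain. Put
$$C_j=(\rho_{j+2}-8W,\ \rho_{j+1})\quad(-2\le j\le J-3),$$
$$P_{ij}=(\pi_{ij},\ \pi_{i,j+1})\quad(0\le j\le J-3).$$
For $0\le j\le J-3$, *block $j$* is the path $C_{j-2},P_{0j},P_{1j},\dots,P_{Ij},C_j$. The last two blocks are shorter:

- block $J-2$ is $C_{J-4}$, $P_{0,J-2}=(\rho_{J-2},\rho_{J-1})$, $C_{J-2}=(r,\rho_{J-1})$;
- block $J-1$ is $C_{J-3}$, $P_{0,J-1}=(\rho_{J-1}-W,r)$.

Layer $\epsilon$ consists of an initial step from $(0,0)$ to $C_{\epsilon-2}$, followed by the blocks with $j\equiv\epsilon\pmod2$. Thus block $j$ has its $B$-elements on side $j$ and its $A$-elements on side $j+1$. The steps are filled as follows.

**Initial steps.** The $A$-elements have score $16W$. In layer $1$ they form the *$A$-flank* of row $0$. The $16W$ $B$-elements have score $0$, except for one *starter*.

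**Long steps,** from $C_{j-2}$ to $P_{0j}=(\rho_j-p,\ \rho_{j+1}-p')$. The $B$-elements have score $\rho_j-6W$ and form the *$B$-flank* of row $j$. The $8W-p$ $A$-elements are called *posts*. Of these, $p$ have offset $n_j/2$ and the rest have offset $3n_j/4$. Direct calculation gives excess $6Wp'-pp'=O(W^2)$.

If $j$ is a leaf index, we lower $W^6$ elements of the $B$-flank by $W$. In all cases we then replace one post of offset $3n_j/4$ by a *corrector*. When $j$ is a leaf index, this corrector is also called a *marker*.

**Cell steps,** from $P_{i-1,j}$ to $P_{ij}$, of level $d$. The $B$-elements include the second switch of cell $(i,j)$, and the $A$-elements include the first switch of cell $(i,j+1)$, when these exist. One further element is a corrector. The rest are *frame elements*, with scores $o+(-1)^j\kappa q_d$, where $\kappa\in\{1,3\}$. Here $o=o_{ij}$ for $B$-elements and $o=o_{i,j+1}$ for $A$-elements.

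**Flat steps,** ending at $C_j$ with $j\ge0$. The $A$-elements have score $\rho_{j+1}$ and form the *$A$-flank* of row $j+1$. The at most $3w$ $B$-elements are frame elements with score $\rho_j+(-1)^jw$. The excess lies in $[0,W^2]$.

It remains to choose the correctors, the starters and the numbers $\kappa$.

**Lemma 3.1.** *The choices can be made so that the following hold.*

1. *Both layers end with slack zero. The slack at each $C_j$ lies in $[0,2W^2]$. For $j\le J-3$, the slack at $P_{ij}$ lies in $g_{ij}q_0+[q_{-1},3q_{-1}]$.*
2. *Frame elements and correctors have scores divisible by $Q$. Their phases are represented by positive numbers in layer $0$ and negative numbers in layer $1$, whose absolute values sum to less than $1$.*
3. *The corrector of a long step has offset $3n_j/4+O(W^2)$, plus $W^7$ if it is a marker. The starters have scores less than $W$.*
4. *All steps are safe, and they stay safe if the two switches of any cells are exchanged.*

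*Proof.* We work backwards through each layer, prescribing slack zero at its end. By the remark after (3.1), we can place a corrector in any interval of length $2q_{-1}$, with a phase of the required sign and of size at most $2/\lambda$.

Consider a cell step. Its excess is the sum of the differences between its scores and the midpoints of the corresponding cells. Since $e_j+e_{j+1}=4(-1)^j$, using the same $\kappa$ throughout gives excess
$$(-1)^j\ell_i\big(2\kappa q_d-4(q_1+\dots+q_d)\big)+O(q_d).$$
For $\kappa=1$ and $\kappa=3$ these values have opposite signs and size at least $\ell_iq_d$. The excess we need has size at most $q_1$. By changing the values of $\kappa$ one at a time, we can get within $O(q_d)$ of it. We then replace one frame element by a corrector at distance $O(q_d)$, so that the slack at the start of the step is in the required range.

In the long step of block $j$, we choose the corrector so that the slack at $P_{I,j-2}$ is in the required range. For $j=0,1$ we instead make the slack at $C_{j-2}$ lie in $[q_{-1},3q_{-1}]$, and take this number as the score of the starter. This proves 1 and 3.

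The frame elements of a cell step of level $d$ have phases of the correct sign and of size at most $4\theta_d$, and there are at most $4\Lambda q_d$ of them. Flat steps are similar. There are at most $\Lambda$ steps, so by (3.1) the total is $O(\Lambda^2Q/\lambda)<1$. This proves 2.

In initial and flat steps all $A$-offsets are equal. In a cell step all scores are within $\ell_i/10$ of the midpoints. In a long step the offsets lie in $[n_j/2,n_j]$ and $[W,2W]$. This proves 4. ∎

Each layer has $r$ elements on side $1$ and final slack zero, and all scores on side $0$ are at most $r$. So Lemma 2.2 applies. It gives a sequence of length $O(\Lambda M)=2^{O(\log^3N)}$, computable in time polynomial in its length. To prove Theorem 1.1, it suffices to show that there is a valid splitting if and only if the grid problem has a solution.

### 3.3 From a solution to a splitting

Given a solution $(x_{ij})$, exchange the two switches of cell $(i,j)$ whenever $x_{ij}=1$. Since $m_{Ij}=0$ for every $j$, the only slacks that change are those at the points $P_{ij}$. The slack at $P_{ij}$ increases by $\Delta_{j+1}m_{i,j+1}-\Delta_jm_{ij}$, where $m_{ij}=0$ for $j>T$. So it is at least
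$$q_0(g_{ij}+m_{i,j+1}-m_{ij})+q_{-1}-2Q\ge0.$$
By Lemma 2.3, the splitting is valid.

### 3.4 From a splitting to a solution

Now fix a valid splitting. Two elements of score zero on opposite sides cannot be in the same layer. So, after interchanging the layers if necessary, all zeros are $B$-elements. Then every element of score less than $15W$ is a $B$-element, since an $A$-element beats all $16W-1$ zeros on the opposite side. We say that an element is *moved* if it is not in its template layer. The starters and the $B$-flank of row $0$ are not moved.

**Lemma 3.2.** *No frame element or corrector is moved. On each side, the vectors $\mathbf k$ of the switches moved from $A$ to $B$ have the same sum as those of the switches moved from $B$ to $A$.*

*Proof.* In both the template and the given splitting, the total score of layer $0$ is a multiple of $r$, and hence of $W$. Give a moved element the sign $+$ if it enters layer $0$, and $-$ if it leaves. The signed sum of the moved scores is then divisible by $W$.

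Apart from switches, all moved scores are multiples of $Q$. So the signed total of the last sums in (3.2) is divisible by $Q$. It is less than $Q$ in absolute value, and therefore zero. Each power of $\Gamma$ in it has a coefficient of size at most $2\Lambda^2<\Gamma/2$, so all these coefficients vanish. This is the second assertion.

It follows that the switches contribute a multiple of $W$. So do all other moved elements except the frame elements and correctors. The signed phases of the latter therefore sum to an integer. By Lemma 3.1, they are all negative and their sum exceeds $-1$, so there are none. ∎

On each side, define
$$\phi(v)=\sum_{z\text{ moved from }A\text{ to }B}(v-z)_+\ -\sum_{z\text{ moved from }B\text{ to }A}(v-z)_+ .$$
We write $\phi'$ for the right derivative. The side will be clear from the argument.

Let $(u,v)$ be one of the points $P_{ij}$ with $j\le J-3$, or $C_j$ with $-1\le j\le J-3$, and let $\bar\sigma$ be its template slack. The template elements of its layer that precede it are exactly the $B$-elements of score at most $u$ and the $A$-elements of score at most $v$. In the given splitting, the sets defined by these conditions have sizes $v+\phi'(u)$ and $u-\phi'(v)$. Their slack is $\bar\sigma-\phi(u)+\phi(v)+\phi'(u)\phi'(v)$. Hence
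$$\phi(u)\le\phi(v)+\bar\sigma+\phi'(u)\phi'(v).\tag{3.3}$$

The next two lemmas are proved in Section 4. On side $j$, put $s_j=\phi'(\rho_j)$ and $s'_j=\phi'(\rho_{j+2}-8W)$.

**Lemma 3.3.** *For $-1\le j\le J-3$, we have $s_j=O(W)$ and $s_j'=O(W)$.*

**Lemma 3.4.** *For $0\le j\le T+1$, the only moved elements on side $j$ with score at most $\rho_j$ are switches. In each row, equally many switches are moved in the two directions.*

*Proof of Theorem 1.1.* Write $\phi_{ij}=\phi(\pi_{ij})$. Row $0$ has no switches, so $\phi_{i0}=0$. All switches on side $T+1$ come before row $T+1$. By Lemmas 3.2 and 3.4 and formula (3.2), their signed scores sum to zero. So $\phi_{i,T+1}=0$ as well.

All the slopes involved are at most $\Lambda$ in absolute value, and (3.3) gives
$$\phi_{ij}\le\phi_{i,j+1}+g_{ij}q_0+4q_{-1}\qquad(0\le j\le T).\tag{3.4}$$
Summing over $j$ from either end shows that $|\phi_{ij}|\le\Lambda q_0$ and $|\phi_{0j}|\le\Lambda q_{-1}$.

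We have $\phi'(\pi_{0j})=0$. Suppose that $\phi'(\pi_{i-1,j})=0$ and that exactly one switch of cell $(i,j)$ is moved. Then $|\phi_{ij}-\phi_{i-1,j}|\ge\ell_i/3>2\Lambda q_0$, which is impossible. By induction on $i$, each cell has both or neither of its switches moved. Put $x_{ij}=1$ in the first case and $x_{ij}=0$ otherwise. Then
$$\phi_{ij}=\phi_{0j}+\Delta_jm_{ij}=q_0m_{ij}+O(\Lambda q_{-1}).$$
Since $q_0=(1+o(1))\lambda q_{-1}$ and the $m_{ij}$ are integers, (3.4) implies (2.1). Together with Section 3.3 and Lemma 2.4, this proves the theorem. ∎

## 4 The postponed proofs

### 4.1 The corridors are intact

For odd $j$ with $-1\le j\le J-1$, let *cut $j$* be the set of elements on side $1$ with score at most $\rho_j+W$, together with those on side $0$ with score at most $\rho_{j+1}-8W$.

Suppose that layer $0$ has $\bar x+a$ elements on side $1$ and $\bar y+b$ elements on side $0$ in this cut, while layer $1$ has $\bar x-a$ and $\bar y-b$. The averages $\bar x$ and $\bar y$ do not depend on the splitting. For $1\le j\le J-3$, the template counts are $(\rho_{j+1}-8W,\rho_j)$ and $(\rho_{j+1},\pi_{0j})$. Checking the two end cases as well, we obtain
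$$\bar x=\rho_{j+1}-4W\quad(j<J-1),\qquad\rho_j-W\le\bar y<\rho_j\quad(j>-1).$$
Also $\bar x=r$ for $j=J-1$, and $\bar y=8W$ for $j=-1$.

Let $\sigma^0$ and $\sigma^1$ be the slacks of the cut in the two layers. Their sum is the total score of the cut minus $2\bar x\bar y+2ab$. In the template, $a$ and $b$ are $O(W)$ and both slacks are $O(W^2)$. Indeed, in layer $0$ the cut ends at $C_{j-1}$, and in layer $1$ it differs from an initial part of the chain by $O(W)$ elements, each changing the slack by $O(W)$. So in every splitting,
$$\sigma^0+\sigma^1=O(W^2)-2ab.\tag{4.1}$$

Call the cut *balanced* if $|a|,|b|\le20W$. In that case, only $O(W^2)$ arcs leave it in either tournament.

*Proof of Lemma 3.3.* It suffices to show that every cut is balanced. Each of $s_j,s'_j$ differs by $O(W)$ from the change in one of the counts at cut $j$ or cut $j+1$.

Cut $-1$ is balanced because it has only $24W$ and $16W$ elements on the two sides. Cut $J-1$ contains everything and has $a=0$. Fewer than $r$ elements of side $1$ lie outside row $J-1$, so each layer contains an element of that row. Each layer therefore has at least $\rho_{J-1}-7W$ elements on side $0$, and this cut is balanced too.

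The other cuts correspond to nodes of the tree, and we treat them from the root downwards. Consider a node $(h,v)=(n_j,n_{j+1})$. Its subtree has indices $k+2,\dots,l-1$, where $k$ and $l$ are odd, and by induction cuts $k$ and $l$ are balanced. Call rows $k+2,\dots,l-1$ *inner*. Apart from the inner rows, the elements in cut $l$ but not in cut $k$ are row $k+1$, row $l$, and $O(\Lambda W)$ posts and correctors.

Fix a layer and a tournament realising it. Let $Z$ be the set of its elements in cut $l$ but not in cut $k$. Call an inner row *present* if it has more than $W^3$ elements in $Z$.

**Claim 4.1.** *Some inner row is present.*

Suppose not. We work modulo $M$, and recall that every $\rho_i$ is congruent to $16W$. The total score of the layer in a cut equals its slack plus the product of its two counts. At cuts $k$ and $l$ the counts are congruent to $O(W)$ and the slacks are $O(W^2)$. Therefore
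$$\sum_{z\in Z}(z-16W)\equiv O(W^2)\pmod M.\tag{4.2}$$
We now evaluate this sum in another way. Elements of $A$-flanks contribute zero. Neither $k+1$ nor $l$ is a leaf index, so each element of the $B$-flanks of these two rows contributes $-6W$. Every flank has size congruent to $O(W)$.

One of the two layers has at least $\rho_{k+1}-4W$ elements of side $1$ in cut $k$. Any member of the $B$-flank of row $k+1$ in that layer loses to one of them, which gives an arc leaving the cut. So that layer has only $O(W^2)$ members of this flank, and the other layer has the rest. In either case, the number of them in $Z$ is congruent to $O(W^2)$.

Similarly, one layer has fewer than $\rho_l$ elements of side $0$ in cut $l$. Any member of the $A$-flank of row $l$ in that layer beats an element outside the cut. So the number of members of this flank in $Z$ is also congruent to $O(W^2)$.

Only $O(\Lambda W^3)$ elements of $Z$ lie outside the flanks of rows $k+1$ and $l$. The number of elements of $Z$ on side $1$ is congruent to $O(W)$. Hence the number of members of the $B$-flank of row $l$ in $Z$ is congruent to $O(\Lambda W^3)$.

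Each of the $O(\Lambda W^3)$ elements outside these flanks contributes $O(W^2)$, plus $W^7$ if it is a marker. Every leaf of the subtree supplies one marker to each layer, and markers are not moved, by Lemma 3.2. So $Z$ contains $\mu$ markers, where $1\le\mu\le\Lambda$. Now (4.2) gives
$$\mu W^7\equiv O(\Lambda W^5)\pmod{W^9},$$
which is impossible. This proves the claim.

**Claim 4.2.** *The layer contains at least $0.9h$ elements of row $j$ and at least $0.9v$ elements of row $j+1$.*

Form a graph on $Z$ by joining an element of side $0$ to an element of side $1$ when the former beats the latter. Since cuts $k$ and $l$ are balanced, an element $z$ has degree $z-\rho_{k+1}+O(W^2)$ if it is on side $0$, and degree $\rho_l-z+O(W^2)$ if it is on side $1$. So, up to an error $O(W^2)$:

- the degree in an even inner row is the sum of the $n_i$ over the earlier odd indices $i$ of the subtree;
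- the degree in an odd inner row is the sum of the $n_i$ over the later even indices $i$ of the subtree;
- the degree in rows $k+1$ and $l$ is zero.

Rows $k+1$ and $l$ have total degree $O(\Lambda MW^2)$. So each present row has an element with only $O(\Lambda M/W)$ neighbours in these two rows. Posts, correctors and absent rows account for $O(\Lambda W^3)$ further neighbours. Every inner degree is at least $M$, so we conclude:

$(*)$ If the sum described above equals $X$ for a present row, then the present rows on the other side have at least $0.99X$ elements in $Z$.

Define the *depth* of an even inner row as the largest $t$ such that its node lies in the subtree of the $t$-th left descendant of our node. Define the depth of an odd inner row in the same way, using right descendants. An even row of depth $t$ has $X\ge h/100^t$. Since row $i$ has $2n_i+O(W)$ elements, the odd rows of depth at least $t$ have at most $3h/100^{2t}$ elements in total. The same statements hold with the parities interchanged and $v$ in place of $h$.

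Let $t$ be the least depth of a present row, and suppose that it is attained by an even row; the other case is symmetric. By $(*)$ we have $0.99h/100^t\le3h/100^{2t}$, so $t=0$. Thus the odd inner rows have at least $0.99h$ elements in $Z$. Those other than row $j$ have at most $0.03h$ elements in total, so row $j$ has at least $0.9h$ elements in $Z$. In particular row $j$ is present. It has $X\ge v$, and applying $(*)$ again gives the bound for row $j+1$. This proves the claim.

We can now show that cut $j$ is balanced. Claim 4.2 holds for both layers and cut $k$ is balanced, so at cut $j$ we have $|a|\le0.2h$.

Suppose that $|b|\ge7W$. In the layer with $\bar y-|b|$ elements of side $0$ in the cut, remove the elements of row $j$ from the cut. This lowers the slack by at least $0.9h(|b|-7W)$, and the slack remains non-negative. By (4.1),
$$0.9h(|b|-7W)\le O(W^2)+0.4h|b|.$$
So in any case $|b|\le13W$.

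Suppose that $|a|\ge5W$. In the layer with $\bar x+|a|$ elements of side $1$ in the cut, add the elements of row $j+1$ to the cut. In the same way,
$$0.9v(|a|-5W)\le O(W^2)+26W|a|.$$
So in any case $|a|\le6W$. Hence cut $j$ is balanced, which completes the induction. ∎

### 4.2 Only switches move

*Proof of Lemma 3.4.* Put $t_j=\phi'(\pi_{0j})$. Let $\nu_j$ be the net number of switches in row $j$ that are moved from $A$ to $B$, and set $t_{-1}=\nu_{-1}=0$. Between $\pi_{0j}$ and $\rho_j$ only switches and the $A$-flank can be moved, so
$$s_j\ge t_j+\nu_j.\tag{4.3}$$
This also holds for $j=-1$.

We prove by induction that, for $0\le j\le J-2$,
$$0\le t_j\le3\Lambda,\qquad|\phi(\rho_j)|\le3(j+1)\Lambda w,\qquad|\phi(\pi_{0j})|\le\Lambda^3w.\tag{4.4}$$
Recall that $\Lambda^4w=o(W)$. On both sides no element of score less than $16W$ is moved. So $\phi(\rho_{-1})=0$, and (4.4) holds for $j=0$.

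Assume (4.4) up to some $j\le J-3$, and write $s=s_{j-1}$ and $s'=s'_{j-1}$. On side $j+1$, the only movable elements after $\rho_{j-1}$ and before row $j+1$ are the posts of block $j$. They are $A$-elements with offsets $n_j/2$ and $3n_j/4$. So $\phi$ has successive slopes $s\le s''\le s'$ there. Put
$$K=(2s+s''+s')\,n_j/4,$$
which is a multiple of $M$. Then
$$\phi(\rho_{j+1}-8W)=\phi(\rho_{j-1})+K-8Ws'.$$
Inequality (3.3) at $C_{j-1}$, together with Lemma 3.3, gives $K\le O(W^2)$.

Let $\xi\ge0$ be the number of moved elements in the $B$-flank of row $j+1$. Each of them is at least $5W$ to the left of $\pi_{0,j+1}$. So $t_{j+1}=s'-\xi$ and
$$\phi(\pi_{0,j+1})\le\phi(\rho_{j-1})+K+3w|s'|-5W\xi.$$
Now (3.3) at $P_{0j}$, together with $0\le t_j\le3\Lambda$, gives
$$5W\xi\le K+(3w+3\Lambda)|s'|+o(W).\tag{4.5}$$
Hence $K\ge-O(W^2)$. As $K$ is a multiple of $M$, it is zero.

It follows that $s\le0\le s'\le-3s$. By (4.3) we have $s\ge-\Lambda$, so $s'\le3\Lambda$. Now (4.5) gives $\xi=0$, and thus $t_{j+1}=s'\in[0,3\Lambda]$. Finally,
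$$|\phi(\pi_{0,j+1})-\phi(\rho_{j-1})|\le9\Lambda w,$$
and $\phi(\rho_{j+1})-\phi(\rho_{j-1})$ is the contribution of the switches in row $j+1$, which has size at most $3\Lambda w$. This proves (4.4) for $j+1$.

We have shown that $s_j\le0\le t_j$ for $-1\le j\le J-4$, and that the $B$-flanks of these rows are not moved. By (4.3), $\nu_j\le0$ for all these $j$, which include every row with switches. The coordinate $k_{D+1}$ in Lemma 3.2 shows that the $\nu_j$ sum to zero on each side. So every $\nu_j$ is zero, and then (4.3) gives $s_j=t_j=0$. Equality in (4.3) means that no $A$-element of score $\rho_j$ is moved. Also $s=0$ implies $s'=0$, so no post between these rows is moved. ∎

## 5 The loss in the reduction is necessary

We prove Proposition 1.3. The notation of Sections 3 and 4 is no longer in force.

We may assume that the entries of the sequence $d$ are less than $n$ and sum to $2m$. Let $V=\{0,\dots,n\}$. For a list $X$, put $\Psi_X(v)=\sum_{x\in X}(x-v)_+$, and let $N_X(v)$ be the number of entries that are at least $v$. For a partition $d=A\cup B$, put
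$$R(k,l)=m-kl-\Psi_A(l)-\Psi_B(k).$$
The $k$ largest entries of $A$ sum to $\min_l(kl+\Psi_A(l))$, and the minimum is attained at the $(k+1)$-th largest entry, or at $0$ if there is none. So, by the Gale–Ryser theorem, $d$ is realisable if and only if there are a partition with $\Sigma A=m$ and a map $f:V\to V$ with $R(k,f(k))\ge0$ for all $k$. Moreover, $f$ may be taken non-increasing.

Suppose that $d$ is realisable. Choose $(A,B,f)$, with $f$ non-increasing, so that $|f(V)|$ is least and, subject to this, $\sum_kR(k,f(k))$ is greatest.

**Lemma 5.1.** *Let $x_0<\dots<x_t$, with $t\ge4$, have distinct images $y_i=f(x_i)$. Then $[x_0,x_t)$ contains at least $y_2-y_{t-2}$ entries of $B$, and $[y_t,y_0)$ contains at least $x_{t-2}-x_2$ entries of $A$.*

*Proof.* The increments of $R$ in its two arguments are $N_B(k)-l$ and $N_A(l)-k$, so $R$ is concave in each argument. Let $0<i<t$, and write $f^{-1}(y_i)=[k,k']$, $l=f(k-1)$ and $l'=f(k'+1)$. Both $R(k',l)$ and $R(k,l')$ are negative, as otherwise we could remove $y_i$ from the image of $f$. Compare these with the non-negative values at $(k-1,l)$, $(k',y_i)$, $(k'+1,l')$ and $(k,y_i)$. This gives
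$$N_B(x_{i+1})<y_{i-1},\quad N_A(y_{i-1})<x_{i+1},\quad N_B(x_{i-1})>y_{i+1},\quad N_A(y_{i+1})>x_{i-1}.$$
Apply these with $i=1$ and $i=t-1$. ∎

Put $T=\lceil\sqrt{2\log_2n}\,\rceil+1$ and $K=2^T$, so that $K^T>n^2$. Let
$$\omega=8K^2T\lceil1+\log_2n\rceil^2\,6^{T+1}=2^{O(T)}.$$

**Lemma 5.2.** *In the ordered set $U=f^{2T+1}(V)$, every $x$ is at most $\omega$ places from $f^2(x)$.*

*Proof.* Suppose not. Taking preimages, we obtain points $x_{ij}$ $(0\le i\le\omega,\ -T\le j\le T+1)$ with $x_{i,j+1}=f(x_{ij})$. Each row $j$ is strictly monotone in $i$, and runs from $\rho_j=x_{0j}$ towards $\rho_{j+2}=f^2(\rho_j)$ without reaching it. For an interval $I$ of indices $i$, let $\ell_j(I)$ be the distance it spans in row $j$. Put
$$\mu(I)=\min_{|j|\le T}K^{|j|}\ell_j(I)\ell_{j+1}(I)\in[1,n^2].$$
Call $I$ *good* if $\mu(I')\ge\mu(I)/K$ whenever $I'$ is the second or fifth sixth of $I$. By repeatedly passing to a sixth that violates this, we find in every interval of length $6^{T+1}$ a good interval of length at least $36$.

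Let $I$ be good, with its minimum attained at $j$. Then $|j|<T$. Write $\ell=\ell_j(I)$ and $\ell'=\ell_{j+1}(I)$. For both sixths $I'$ and each $j'\in\{j-1,j,j+1\}$, we have $\ell_{j'}(I')\ell_{j'+1}(I')\ge\ell\ell'/K^2$. Hence
$$\ell_{j\pm1}(I')\ge\ell'/K^2,\qquad\ell_j(I'),\ \ell_{j+2}(I')\ge\ell/K^2.$$
Call an entry of $A$ and an entry of $B$ an *inversion* if the former comes strictly earlier along a row. Apply Lemma 5.1 to the two halves of $I$. It shows that $I$ contains at least $\ell'/K^2$ disjoint inversions of length at most $\ell$ in row $j$, and at least $\ell/K^2$ disjoint inversions of length at most $\ell'$ in row $j+1$.

By the choice of $\omega$, there are $4K^2$ good intervals with disjoint interiors that have the same $j$, $\lfloor\log_2\ell\rfloor$ and $\lfloor\log_2\ell'\rfloor$. So, for some $p$ and $q$, the later half of them contain $p$ inversions in row $j$ of length at most $q$. The earlier half contain $q$ inversions in row $j+1$ of length at most $p$.

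By a folklore pigeonhole argument, also cited in [17], some non-empty subfamilies of these two families have the same total length $h$. Indeed, suppose that the first family has the smaller total. Each of its $p+1$ partial sums falls short of a partial sum of the second family by one of $0,\dots,p-1$, and two of these differences agree. The other case is symmetric.

Since $f$ is non-increasing, rows $j$ and $j+1$ run in opposite directions and do not overlap. Exchange the entries of the chosen inversions between $A$ and $B$. Then $\Psi_B$ changes by a function $\phi$ that rises by $h$ along each of the two rows and is constant elsewhere. In particular $\phi(0)=\phi(n)=0$, so $\Sigma A$ is unchanged.

Let $\xi$ be a point $x_{ij}$ separating the earlier intervals from the later ones. The rise in row $j$ takes place between $\xi$ and $\rho_{j+2}$, and the rise in row $j+1$ takes place between $\rho_{j+1}$ and $f(\xi)$. By monotonicity of $f$, for every $k$ either $\phi(k)$ is the minimum of $\phi$ or $\phi(f(k))$ is its maximum. So $R(k,f(k))$ changes by $\phi(f(k))-\phi(k)\ge0$, and the change is $h$ when $k=\xi$. This contradicts the choice of $(A,B,f)$. ∎

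For $U\subseteq V$ with $f(U)\subseteq U$, let $H(U)$ be the graph on $U$ that joins consecutive elements and joins each $x$ to $f(x)$.

**Lemma 5.3.** *The graph $H(V)$ has treewidth $2^{O(T)}$.*

*Proof.* First let $U=f^{2T+1}(V)$, and relabel its elements as $1,\dots,u$. Let $c$ be the largest element with $c\le f(c)$. Move a pair $(x,y)$ monotonically, by unit steps, from $(1,u)$ to $(c,c)$, passing through $(x,f(x))$ for every $x\le c$. At each position, take the bag of all elements within $\omega+1$ of $x$ or $y$.

The bags containing any given element are consecutive. Each $y>c$ is visited at a position with $f(x)\le y\le f(x-1)$, or with $x=1$ and $y\ge f(1)$, or with $x=c$ and $y\le f(c)$. In each case, Lemma 5.2 shows that $f(y)$ is within $\omega+1$ of $x$. So this is a path decomposition of $H(U)$ with bags of size $O(\omega)$.

It now suffices to show that passing from $H(f(U))$ to $H(U)$ multiplies the bag size by at most a constant. In every bag, replace each $y\in f(U)$ by $y$ and the two ends of the interval $f^{-1}(y)\cap U$. Let $U'$ be the set of elements that now occur.

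An element $z$ occurs only on behalf of $z$ or $f(z)$, and these are equal or adjacent, so its bags form a subtree. Each $z\in U'$ shares a bag with $f(z)$. Consecutive elements of $U'$ either are ends of adjacent fibres, or lie in the same fibre. In both cases they share a bag. So we have a tree decomposition of $H(U')$.

The remaining elements form runs between consecutive $z,z'\in U'$ in a single fibre $f^{-1}(y)$. The clique $\{z,z',y\}$ lies in some bag, and we attach the run to this bag by a path of bags of size four. ∎

*Proof of Proposition 1.3.* The pathwidth of a graph exceeds its treewidth by a factor of at most $O(\log n)$ [10]. So $H(V)$ has a path decomposition with bags of size at most $p=2^{O(T)}$.

Give each $v\in V$ the label $(\Psi_A(v),N_A(v),f(v))$. A labelling comes from a solution exactly when:

- $\Psi_A(0)=m$ and $\Psi_A(n)=N_A(n)=0$;
- $\Psi_A(v)=\Psi_A(v+1)+N_A(v+1)$;
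- $N_A(v)-N_A(v+1)$ lies between $0$ and the multiplicity of $v$ in $d$;
- $R(v,f(v))\ge0$, where $\Psi_B=\Psi_d-\Psi_A$.

Consider states in which every $v$ is unseen, active or finished, and at most $p$ values are active, each with a label. We allow two moves. We may activate an unseen $v$ with a label, provided that $f(v)$ is not finished and all conditions among active values hold. We may finish an active $v$, provided that none of $v-1$, $v+1$ and $f(v)$ is unseen.

Any sequence of moves that finishes every value checks every condition. Conversely, if $d$ is realisable, the path decomposition supplies such a sequence. A finished value is never next to an unseen one, so there are $n^{O(p)}$ reachable states. We search them all. ∎

## 6 Concluding remarks

Subject to standard assumptions, the degree sequences of bipartite graphs admit no criterion of Erdős–Gallai type. We mention two questions that remain.

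**The exponent.** Is the complexity of BDR $2^{2^{(\log n)^{\gamma+o(1)}}}$ for some $\gamma$, and if so, what is $\gamma\in[1/3,1/2]$? The third logarithm in Theorem 1.1 comes only from the $2D+4$ digits in (3.2). If $Q$ could be taken polynomial in $N$, the two bounds would match.

**Counting.** How many sequences of length $n$ have a bipartite realisation? The method of [1] starts from an exact criterion, which is not available here. Our hard instances are very special, however, and there may still be a simple criterion that is correct for almost all of the relevant sequences.
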